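\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ln}[1]{\|#1\|_{L^2}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\textbf{Approximate Unitary Similarity\\ from Words of Logarithmic Length}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We ask how long the words in Specht's trace criterion must be if two tuples of $n\times n$ matrices need only be close to unitarily similar in the normalized Hilbert--Schmidt norm. Exact similarity requires length at least $n$. We show that for every fixed small error the answer is $\Theta(\log n)$, with a constant that is polynomial in the inverse error and independent of the number of matrices. The proof has two parts. First, if traces agree up to length $k$, then the semidefinite relaxation of the distance between the two orbits is $O(\log n/k)$, and this rate is sharp. Second, the distance between the orbits is bounded by a fixed power of its relaxation, uniformly in the dimension. No irreducibility, spectral gap, or amenability condition is needed.
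\end{abstract}

\noindent MSC CLASSIFICATION: 15A21, 15A60, 16R30, 46L54, 90C22

\noindent KEY WORDS: Specht's Theorem, Trace Invariants, Unitary Orbits, Hilbert--Schmidt Norm, Noncommutative Moments, Semidefinite Relaxation, Free Wasserstein Distance.

\section{Introduction}

This paper concerns what the traces of short words reveal about a tuple of matrices. By the theorem of Specht (1940) and its extension by Wiegmann (1961), two tuples of $n\times n$ matrices are simultaneously unitarily similar exactly when each word in the matrices and their adjoints has the same trace for both. How long the words must be is an old question. We study its approximate form: if the traces agree up to length $k$, how far apart can the two unitary orbits be in the normalized Hilbert--Schmidt norm?

Two familiar facts suggest opposite answers. For one self-adjoint matrix, a bounded number of moments determines the eigenvalue distribution to any prescribed accuracy, so one might hope that $k$ need not grow with $n$. On the other hand, exact similarity requires $k\ge n$, and a general tuple has no spectral picture, so one might expect that $k$ must grow like a power of $n$. Neither guess is right. The correct order is $\log n$.

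We obtain four results. First, we relax the distance between orbits by allowing a unital quantum channel in place of a unitary conjugation. We show that agreement of traces up to length $k$ forces the relaxed distance to be $O(\log n/k)$. The constant does not depend on the number of matrices, and the traces need only agree up to an error exponentially small in $k$.

Second, we show that this rate cannot be improved. The examples are single real matrices built from Ramanujan graphs of large girth.

Third, we show that a channel can be rounded to one unitary of the original size, with a loss that is polynomial and independent of the dimension. This is not a consequence of convexity, because unital channels need not be mixtures of unitary conjugations (Landau and Streater, 1993). It follows that the free Wasserstein distance between matrix tuples is H\"older equivalent to the distance between their orbits, uniformly in $n$.

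Fourth, we combine these results. Words of length $O(\varepsilon^{-C}\log n)$ determine every suitably normalized tuple to within $\varepsilon$, and length $\Omega(\varepsilon^{-1}\log n)$ is necessary. This settles the dependence on the dimension. We do not determine the best power of $\varepsilon$.

Earlier bounds on word length address exact similarity. Pearcy (1962) obtained $2n^2$, and the work of Razmyslov (1974) and Procesi (1976) gives $n^2$. Further progress has come from the length problem for matrix algebras posed by Paz (1984). Pappacena (1997) obtained $O(n^{3/2})$, Shitov (2019) obtained $O(n\log n)$, which Sprung (2026) refined, and the recent preprint arXiv:2612.41381 gives a linear bound. No result on exact similarity can go below $n$. We know of no earlier sublinear bound for the approximate problem that applies to arbitrary tuples. Marcoux, Mastnak, and Radjavi (2007) give versions of Specht's theorem in which the traces are close rather than equal, and Marcoux and Zhang (2021) study the criterion in UHF algebras.

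Work in operator algebras explains why the dimension must enter. Building on Connes (1976), Jung (2007) showed that amenability characterizes those noncommutative distributions whose matrix approximations are unique up to approximate conjugacy. Gangbo, Jekel, Nam, and Shlyakhtenko (2022) showed that convergence of moments does not imply convergence in the Wasserstein distance of Biane and Voiculescu (2001). They also discuss couplings defined by channels. Our results identify the number of moments at which this obstruction disappears in dimension $n$.

Several of our tools are borrowed. The relaxation is the one used for the noncommutative Grothendieck inequality by Naor, Regev, and Vidick (2014), and we use their device for completing a subnormalized solution. Obtaining almost invariant vectors from small entropy increments is familiar from random walks on groups (Kaimanovich and Vershik, 1983; Erschler and Karlsson, 2010). The use of almost central Hilbert--Schmidt operators goes back to Connes (1976), and the Chebyshev truncation to Carne (1985). Our rounding step uses a matrix analogue of the first-return construction of Kac (1947).

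Section~\ref{sec:setup} introduces the problem and gives examples. Section~\ref{sec:couplings} treats the relaxed distance, Section~\ref{sec:rounding} treats rounding, and Section~\ref{sec:length} states the bounds on word length. Section~\ref{sec:conclusion} concludes. The proofs are collected in Appendix~\ref{app}.

\section{Setup, Examples, and Objectives}\label{sec:setup}

\subsection{Setup}

Let $M_n$ denote the $n\times n$ matrices over $\mathbb R$ or $\mathbb C$, with $n\ge2$. Results hold over both fields unless we say otherwise. Over $\mathbb R$, ``unitary'' means orthogonal. We write $\tau=n^{-1}\Tr$ and $\|X\|_2^2=\tau(X^*X)$, and $\|X\|$ is the operator norm. The letters $c$ and $C$ denote positive absolute constants whose values may change.

A tuple $A=(A_1,\ldots,A_m)$ in $M_n$ is \emph{admissible} if
\[
 \sum_j A_j^*A_j\le I\qquad\text{and}\qquad \sum_j A_jA_j^*\le I .
\]
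A single contraction is admissible, and so is any $m$-tuple of contractions divided by $\sqrt m$. Throughout, $A$ and $B$ are admissible $m$-tuples in $M_n$. The distance between their unitary orbits is
\[
 d(A,B)=\min_{U\text{ unitary}}\Big(\sum_j\|A_j-UB_jU^*\|_2^2\Big)^{1/2}\le 2 .
\]
A \emph{word} $w$ is a product of the letters $x_1,\ldots,x_m,x_1^*,\ldots,x_m^*$, and $w(A)$ is its value at $A$.

\begin{definition}
The tuples $A$ and $B$ are \emph{$k$-equivalent} if $\tau(w(A))=\tau(w(B))$ for all words $w$ of length at most $k$. They are \emph{nearly $k$-equivalent} if $|\tau(w(A))-\tau(w(B))|\le(6m)^{-2k}$ for all such words.
\end{definition}

The classical theory says that $n^2$-equivalent tuples satisfy $d(A,B)=0$ (Razmyslov, 1974; Procesi, 1976). We therefore restrict attention to $1\le k\le n^2$.

\subsection{Examples}

\paragraph*{Example 1: Point sets.} Let $a_1,\ldots,a_n$ and $b_1,\ldots,b_n$ lie in the Euclidean unit ball of $\mathbb R^m$. Let $A_j$ and $B_j$ be the diagonal matrices of their $j$th coordinates. These tuples are admissible. They are $k$-equivalent when the two point sets have the same mixed moments up to degree $k$. $\Box$

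\paragraph*{Example 2: A twisted cycle.} Let $n\ge3$ and index the standard basis by $\mathbb Z/n$. Put $Se_i=e_{i+1}$ and $S'e_i=s_ie_{i+1}$, where one of the signs $s_i$ is $-1$ and the others are $1$. A closed walk of length less than $n$ crosses each edge of the cycle an even number of times. Hence $S$ and $S'$ are $(n-1)$-equivalent, although $S^n=I$ and $S'^n=-I$. So exact similarity requires words of length $n$.

The tuples $A=2^{-1/2}(S,E_{11},\ldots,E_{nn})$ and $B=2^{-1/2}(S',E_{11},\ldots,E_{nn})$, where the $E_{ii}$ are the diagonal matrix units, are $(n-1)$-equivalent for the same reason. If $U$ is real orthogonal with diagonal entries $u_i$, then
\[
 n\sum_j\|A_jU-UB_j\|_2^2\ge\frac12\sum_i(u_i-s_iu_{i+1})^2+\sum_i(1-u_i^2).
\]
The product of the numbers $s_iu_iu_{i+1}$ is nonpositive, so one of them is nonpositive. That index contributes at least $u_i^2/2+1-u_i^2\ge1/2$. Thus $d(A,B)\ge(2n)^{-1/2}$ over $\mathbb R$. $\Box$

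\subsection{Objectives}

\noindent{\bf Word length.} Let $k^*(n,\varepsilon)$ be the least $k$ such that any two $k$-equivalent admissible tuples in $M_n$, with any number of entries, satisfy $d(A,B)\le\varepsilon$. Our aim is to find its order of growth in $n$.

\medskip
\noindent{\bf The relaxed distance.} Define the \emph{energy} of $X\in M_n$ by
\[
 \cE(X)=\frac12\sum_j\big(\|A_jX-XB_j\|_2^2+\|A_j^*X-XB_j^*\|_2^2\big).
\]
Then $d(A,B)^2$ is the least energy of a unitary. A \emph{coupling} is a square-integrable random matrix $K\in M_n$ with $\E KK^*=\E K^*K=I$. We set
\[
 \Delta(A,B)=\min_{K\text{ coupling}}\big(\E\,\cE(K)\big)^{1/2}\le d(A,B).
\]
The objective and the constraints are linear in the matrix of second moments of the real coordinates of $K$. So $\Delta^2$ is the value of a semidefinite program with a compact feasible set. The channel associated with $K$ is $x\mapsto\E KxK^*$.

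\section{From Traces to Couplings}\label{sec:couplings}

This section determines the worst-case size of $\Delta$ under $k$-equivalence.

\subsection{Upper Bound}

\begin{theorem}\label{t:upper}
Let $1\le k\le n^2$ and let $A$ and $B$ be nearly $k$-equivalent. Then
\[
 \Delta(A,B)\le C\,\frac{\log n}{k}.
\]
\end{theorem}

Up to a small correction, the coupling has the form
\begin{equation}\label{eq:K}
 K=\sum_\alpha q_\alpha(A)\,G\,q_\alpha(B)^*,
\end{equation}
where $G$ is a Gaussian matrix and the $q_\alpha$ are noncommutative polynomials of degree at most $k/4$. The expected energy of $K$ is a function of the traces of words of length at most $k$, and so are its errors in the two constraints. It is therefore enough to find polynomials that work when $B=A$. We obtain them from a heat flow generated by $A$. The entropy of the flow never exceeds $2\log n$, so its rate of entropy production is $O(\log n/t)$ at some time before $t$. Up to time $t$, the flow is well approximated by polynomials of degree about $\sqrt{t\log n}$. The choice $t\asymp k^2/\log n$ gives the theorem.

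For point sets nothing is lost in the relaxation, and we obtain a bound that is free of the ambient dimension.

\begin{corollary}\label{c:points}
In Example 1, suppose the mixed moments agree up to degree $k\le n^2$. Then there is a permutation $\pi$ with $\big(n^{-1}\sum_i|a_i-b_{\pi(i)}|^2\big)^{1/2}\le C\log n/k$.
\end{corollary}

\subsection{Lower Bound}

\begin{theorem}\label{t:lower}
For all sufficiently large $n$ and all $1\le k\le\sqrt n$, there are two $k$-equivalent real $n\times n$ contractions $A$ and $B$ such that, over either field,
\[
 d(A,B)\ge\Delta(A,B)\ge c\min\Big\{1,\frac{\log n}{k}\Big\}.
\]
\end{theorem}

Thus Theorem~\ref{t:upper} is sharp for $\log n\le k\le\sqrt n$, already in Specht's original setting $m=1$.

\section{From Couplings to Unitaries}\label{sec:rounding}

We next compare $\Delta$ with $d$. This section makes no assumption on traces.

\begin{theorem}\label{t:round}
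There is an absolute constant $\kappa\in(0,1/2]$ such that $d(A,B)\le4\,\Delta(A,B)^\kappa$ for all admissible $A$ and $B$.
\end{theorem}

A sample from an optimal coupling has small energy on average, but it may have a large kernel. We therefore improve a matrix $X$ in stages. At each stage we link the near-kernel of $X$ to the near-kernel of $X^*$ by paths that move forward along the coupling and backward along $X$. These paths can be long. The main estimate, Lemma~\ref{l:return}, bounds their total energy without reference to their length. As a result, each stage shrinks a smoothed count of the small singular values by a constant factor, while the energy bound grows by only a constant factor.

Over $\mathbb C$, let $d_W(A,B)$ be the infimum of $(\sum_j\|A_j'-B_j'\|_2^2)^{1/2}$ over tuples $A'$ and $B'$ in a common tracial von Neumann algebra that have the same $*$-moments as $A$ and $B$, respectively. For self-adjoint tuples this is the distance of Biane and Voiculescu (2001). It may be attained only in an infinite-dimensional algebra (Gangbo et al., 2022). Nevertheless, it controls the distance inside $M_n$.

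\begin{corollary}\label{c:free}
Over $\mathbb C$, for every integer $N\ge1$,
\[
 \Delta(A,B)\le d_W(A,B)\le d(A\otimes I_N,B\otimes I_N)\le d(A,B)\le4\,\Delta(A,B)^\kappa .
\]
\end{corollary}

\section{Word Length for Approximate Similarity}\label{sec:length}

We can now state the main result.

\begin{theorem}\label{t:main}
(i) If $1\le k\le n^2$ and $A$ and $B$ are nearly $k$-equivalent, then
\[
 d(A,B)\le C\Big(\frac{\log n}{k}\Big)^{\kappa}.
\]
(ii) For all $n\ge2$ and $0<\varepsilon\le1$, we have $k^*(n,\varepsilon)\le C\varepsilon^{-1/\kappa}\log n$.\\
(iii) There is an absolute $\varepsilon_0>0$ such that $k^*(n,\varepsilon)\ge c\,\varepsilon^{-1}\log n$ for all sufficiently large $n$ and all $n^{-1/3}\le\varepsilon\le\varepsilon_0$.\\
In particular, $k^*(n,\varepsilon)=\Theta(\log n)$ for each fixed $\varepsilon\in(0,\varepsilon_0]$.
\end{theorem}

\begin{remark}
Fix $m$ and $\varepsilon$. There are $n^{O(1)}$ words of the length in part (ii), and the tolerance in part (i) at that length is $n^{-O(1)}$. So one fixed list of polynomially many traces, each known to $O(\log n)$ bits, locates every orbit to within $\varepsilon$. $\Box$
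\end{remark}

\begin{remark}
The exponent from our proof is about $10^{-6}$, and we have not tried to optimize it. Some loss is unavoidable over $\mathbb R$: Example 2, with $k=n-1$, shows that part (i) fails for every exponent larger than $1/2$. $\Box$
\end{remark}

\section{Conclusion}\label{sec:conclusion}

Allowing a fixed Hilbert--Schmidt error reduces the word length in Specht's criterion from linear to logarithmic in the dimension, and logarithmic length is necessary. For the relaxed distance we found the sharp rate $\log n/k$. For the orbit distance itself, the best exponent in Theorem~\ref{t:main}(i) remains open, as does the question of whether it is the same over $\mathbb R$ and $\mathbb C$.

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item ``A linear upper bound in Paz's length conjecture'' (2026). Preprint, arXiv:2612.41381.
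\item Biane, P. and D. Voiculescu (2001). A free probability analogue of the Wasserstein metric on the trace-state space. \emph{Geom. Funct. Anal.} 11.
\item Carne, T. K. (1985). A transmutation formula for Markov chains. \emph{Bull. Sci. Math.} 109.
\item Connes, A. (1976). Classification of injective factors. \emph{Ann. of Math.} 104.
\item Erschler, A. and A. Karlsson (2010). Homomorphisms to $\mathbb R$ constructed from random walks. \emph{Ann. Inst. Fourier} 60.
\item Gangbo, W., D. Jekel, K. Nam, and D. Shlyakhtenko (2022). Duality for optimal couplings in free probability. \emph{Comm. Math. Phys.} 396. arXiv:2105.12351.
\item Jung, K. (2007). Amenability, tubularity, and embeddings into $R^\omega$. \emph{Math. Ann.} 338.
\item Kac, M. (1947). On the notion of recurrence in discrete stochastic processes. \emph{Bull. Amer. Math. Soc.} 53.
\item Kaimanovich, V. A. and A. M. Vershik (1983). Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11.
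\item Landau, L. J. and R. F. Streater (1993). On Birkhoff's theorem for doubly stochastic completely positive maps of matrix algebras. \emph{Linear Algebra Appl.} 193.
\item Lubotzky, A., R. Phillips, and P. Sarnak (1988). Ramanujan graphs. \emph{Combinatorica} 8.
\item Marcoux, L. W., M. Mastnak, and H. Radjavi (2007). An approximate, multivariable version of Specht's theorem. \emph{Linear Multilinear Algebra} 55.
\item Marcoux, L. W. and Y. Zhang (2021). On Specht's theorem in UHF $C^*$-algebras. \emph{J. Funct. Anal.} 280.
\item Naor, A., O. Regev, and T. Vidick (2014). Efficient rounding for the noncommutative Grothendieck inequality. \emph{Theory Comput.} 10. arXiv:1210.7656.
\item Pappacena, C. J. (1997). An upper bound for the length of a finite-dimensional algebra. \emph{J. Algebra} 197.
\item Paz, A. (1984). An application of the Cayley--Hamilton theorem to matrix polynomials in several variables. \emph{Linear Multilinear Algebra} 15.
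\item Pearcy, C. (1962). A complete set of unitary invariants for operators generating finite $W^*$-algebras of type I. \emph{Pacific J. Math.} 12.
\item Procesi, C. (1976). The invariant theory of $n\times n$ matrices. \emph{Adv. Math.} 19.
\item Razmyslov, Yu. P. (1974). Trace identities of full matrix algebras over a field of characteristic zero. \emph{Math. USSR Izv.} 8.
\item Shitov, Y. (2019). An improved bound for the lengths of matrix algebras. \emph{Algebra Number Theory} 13.
\item Specht, W. (1940). Zur Theorie der Matrizen II. \emph{Jahresber. Deutsch. Math.-Verein.} 50.
\item Sprung, F. I. (2026). A log-log saving for matrix-algebra length and terseness. Preprint, arXiv:2607.16679.
\item Wiegmann, N. A. (1961). Necessary and sufficient conditions for unitary similarity. \emph{J. Austral. Math. Soc.} 2.
\end{list}}

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

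\section{Proofs}\label{app}

\subsection{Preliminaries}

In the lemmas and in the proofs of Theorems~\ref{t:upper} and~\ref{t:round}, we replace $A$ by the admissible $2m$-tuple $2^{-1/2}(A_1,\ldots,A_m,A_1^*,\ldots,A_m^*)$, and likewise $B$. This leaves $\cE$, $d$, and $\Delta$ unchanged and does not increase any difference of traces. The index $j$ now takes $2m$ values, taking adjoints permutes the entries of both tuples in the same way, and
\[
 \cE(X)=\sum_j\|A_jX-XB_j\|_2^2 .
\]
The function $\cE^{1/2}$ is a seminorm, and admissibility gives
\begin{equation}\label{eq:bounded}
 \cE(X)\le4\|X\|_2^2 .
\end{equation}

For a random matrix we write $\Ln Y^2=\E\|Y\|_2^2$. The quantities $\E YY^*$, $\E Y^*Y$, and $\E\,\cE(Y)$ depend only on the second moments of the real coordinates of $Y$. They are unchanged if $Y$ is replaced by the centered Gaussian matrix with the same second moments. We let $G$ have independent real $N(0,1/n)$ entries, so that
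\begin{equation}\label{eq:G}
 \E\,GxG^*=\E\,G^*xG=\tau(x)I\qquad(x\in M_n).
\end{equation}

For a $2n\times2n$ matrix $Z$, put $\|Z\|_2^2=n^{-1}\Tr Z^*Z$, $\partial_jZ=[A_j\oplus B_j,Z]$, and $\cE(Z)=\sum_j\|\partial_jZ\|_2^2$. Each $\partial_j$ obeys the Leibniz rule and preserves the four $n\times n$ blocks, and $\cE(Z^*)=\cE(Z)$. The two meanings of $\cE(X)$ agree when $X$ is placed in the upper right block. Finally, let
\[
 \varphi(x)=(1+x^2)^{-1/2},\qquad\psi(x)=x\varphi(x).
\]
Both functions are $1$-Lipschitz.

\begin{lemma}\label{l:calculus}
Let $Z$ and $Z'$ be self-adjoint $2n\times2n$ matrices and let $f:\mathbb R\to\mathbb R$ be $1$-Lipschitz. Then:
(i) $\cE(f(Z))\le\cE(Z)$;
(ii) $\|f(Z)-f(Z')\|_2\le\|Z-Z'\|_2$;
(iii) $\sum_j\|\varphi(Z)^{-1}\partial_j\psi(Z)\|_2^2\le4\,\cE(Z)$.
\end{lemma}

\begin{proof}
Let $(\xi_a)$ and $(\xi_b')$ be orthonormal eigenbases of $Z$ and $Z'$, with eigenvalues $z_a$ and $z_b'$. In the first basis, the $(a,b)$ entry of $\partial_jf(Z)$ is $(A_j\oplus B_j)_{ab}(f(z_b)-f(z_a))$. This gives (i). Part (ii) follows from $\langle\xi_a,(f(Z)-f(Z'))\xi_b'\rangle=(f(z_a)-f(z_b'))\langle\xi_a,\xi_b'\rangle$. Part (iii) follows entry by entry, because
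\[
 \frac{\psi(x)-\psi(y)}{\varphi(x)}=(x-y)+\psi(y)\Big(\sqrt{1+y^2}-\sqrt{1+x^2}\Big)
\]
has absolute value at most $2|x-y|$.
\end{proof}

\subsection{Supplementary Lemma: The Heat Flow}

Let $\mathcal H$ be $M_n$ with the inner product $\langle x,y\rangle=\tau(x^*y)$. For $x,y\in\mathcal H$, let $|x\rangle\langle y|$ be the operator $z\mapsto\langle y,z\rangle x$, and let $\lambda(x)$ be left multiplication by $x$. Put $a_j=\lambda(A_j)$. Operators on $\mathcal H$ carry the unnormalized Hilbert--Schmidt norm $\|\cdot\|_\HS$. The \emph{weight} of a formal linear combination is the sum of the absolute values of its coefficients.

\begin{lemma}\label{l:heat}
Let $r\ge64\log n$ be an integer. There is a positive semidefinite operator $\rho=\sum_\alpha p_\alpha|e_\alpha\rangle\langle e_\alpha|$ of trace one, with $(e_\alpha)_{\alpha=1}^{n^2}$ an orthonormal basis of $\mathcal H$, such that:
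\begin{enumerate}
\item[(i)] $\sum_\alpha p_\alpha e_\alpha e_\alpha^*=I$;
\item[(ii)] $\sum_j\|[a_j,\sqrt\rho\,]\|_\HS^2\le128(\log n)^2/r^2$;
\item[(iii)] for each $\alpha$ there is a polynomial $q_\alpha$ of degree at most $2r$ and weight at most $n^{24}(11m)^r$ with $\|q_\alpha(A)-p_\alpha^{1/4}e_\alpha\|_2\le2n^{-8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an operator $\sigma$ on $\mathcal H$, put $\cL\sigma=\sum_j[a_j^*,[a_j,\sigma]]$. Then $\cL$ is self-adjoint, and $\langle\sigma,\cL\sigma\rangle_\HS=\sum_j\|[a_j,\sigma]\|_\HS^2$ shows that $0\le\cL\le4$. Since the tuple is closed under adjoints,
\[
 \cL\sigma=S\sigma+\sigma S-2\sum_ja_j\sigma a_j^*,\qquad S=\sum_ja_j^*a_j .
\]
The maps $\sigma\mapsto e^{-tS}\sigma e^{-tS}$ and $\sigma\mapsto\sum_ja_j\sigma a_j^*$ preserve positivity. By the Lie product formula, so does $e^{-t\cL}$ for $t\ge0$. Let $\rho_0=|I\rangle\langle I|$ and $\rho_t=e^{-t\cL}\rho_0$. We will take $\rho=\rho_t$ for some $t\le t_0:=r^2/(256\log n)$.

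\underline{Part (i):} We have $\cL\lambda(x)=\lambda(\sum_j[A_j^*,[A_j,x]])$, and commutators have trace zero. Hence $e^{-t\cL}\lambda(x)=\lambda(x_t)$ with $\tau(x_t)=\tau(x)$. If $(p_\alpha,e_\alpha)$ are the eigenpairs of $\rho_t$, then
\[
 \tau\Big(x\sum_\alpha p_\alpha e_\alpha e_\alpha^*\Big)=\langle\rho_t,\lambda(x)\rangle_\HS=\langle\rho_0,\lambda(x_t)\rangle_\HS=\tau(x)
\]
for all $x$. This proves (i) for every $t$. Taking $x=I$ gives $\Tr\rho_t=1$.

\underline{Part (ii):} For $b>0$, let $h_b(t)=-\Tr[(\rho_t+b)\log(\rho_t+b)]$. Since $\Tr\cL\rho_t=0$,
\[
 h_b'(t)=\sum_j\big\langle[a_j,\log(\rho_t+b)],[a_j,\rho_t]\big\rangle_\HS\ge4\sum_j\big\|[a_j,\sqrt{\rho_t+b}\,]\big\|_\HS^2 .
\]
The inequality holds entry by entry in an eigenbasis of $\rho_t$, by $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$. Integrate over $[0,t_0]$ and let $b\downarrow0$. The entropy of $\rho_0$ is zero and that of $\rho_{t_0}$ is at most $\log n^2$, so
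\[
 \int_0^{t_0}\sum_j\|[a_j,\sqrt{\rho_t}\,]\|_\HS^2\,\mathrm dt\le\tfrac12\log n .
\]
Hence (ii) holds for some $t\in[0,t_0]$. Fix this $t$.

\underline{Part (iii):} Let $\zeta$ be the difference of two independent Poisson variables of mean $t$, and let $\mathsf T_l$ be the Chebyshev polynomials. The identity $\E\cos(\zeta\vartheta)=e^{-t(2-2\cos\vartheta)}$ says that $e^{-tx}=\E\,\mathsf T_{|\zeta|}(1-x/2)$ for $x\in[0,4]$. Put
\[
 g(x)=\E\big[\mathsf T_{|\zeta|}(1-x/2)\,\mathbf 1\{|\zeta|\le r\}\big].
\]
Let $s=r/(4t_0)\le1$. Since $\cosh s-1\le s^2$, Chernoff's bound gives
\[
 \sup_{x\in[0,4]}|e^{-tx}-g(x)|\le\mathbb P(|\zeta|>r)\le2e^{2t_0s^2-sr}=2e^{-r^2/(8t_0)}=2n^{-32}.
\]
So $\sigma=g(\cL)\rho_0$ satisfies $\|\sigma-\rho\|_\HS\le2n^{-32}$.

For words $u$ and $v$, the map $\cL$ sends $|u(A)\rangle\langle v(A)|$ to a signed sum of $8m$ operators of the same form, each with two more letters in total. So $1-\cL/2$ multiplies weights by at most $1+4m$. By the recursion $\mathsf T_{l+1}(x)=2x\mathsf T_l(x)-\mathsf T_{l-1}(x)$, we can write
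\[
 \sigma=\sum_{u,v}c_{uv}|u(A)\rangle\langle v(A)|,\qquad\sum_{u,v}|c_{uv}|\le(8m+3)^r\le(11m)^r,
\]
with all words of length at most $2r$.

If $p_\alpha<n^{-32}$, take $q_\alpha=0$. Otherwise take $q_\alpha=p_\alpha^{-3/4}\sum_{u,v}c_{uv}\langle v(A),e_\alpha\rangle\,u$. This has the stated weight because $\|v(A)\|_2\le1$. Moreover $q_\alpha(A)-p_\alpha^{1/4}e_\alpha=p_\alpha^{-3/4}(\sigma-\rho)e_\alpha$, which has norm at most $n^{24}\cdot2n^{-32}$.
\end{proof}

\subsection{Supplementary Lemmas: Rounding}

Write $\delta=\Delta(A,B)$. For $X\in M_n$ and $0<\eta\le1$, define
\[
 V_A=(I+XX^*/\eta^2)^{-1/2},\qquad V_B=(I+X^*X/\eta^2)^{-1/2},\qquad R=V_BX^*/\eta .
\]
We place these matrices in the blocks indicated by
\[
 Z=\frac1\eta\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad
 \varphi(Z)=\begin{pmatrix}V_A&0\\0&V_B\end{pmatrix},\qquad
 \psi(Z)=\begin{pmatrix}0&R^*\\R&0\end{pmatrix}.
\]
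Then $R^*R=I-V_A^2$, $RR^*=I-V_B^2$, and $\|R\|<1$. Since $\cE(Z)=2\cE(X)/\eta^2$, Lemma~\ref{l:calculus} gives
\begin{equation}\label{eq:VR}
 \cE(V_A)+\cE(V_B)\le\frac{2\cE(X)}{\eta^2},\qquad
 \cE(R^*)\le\frac{\cE(X)}{\eta^2},\qquad
 \sum_j\|V_B^{-1}\partial_jR\|_2^2\le\frac{8\cE(X)}{\eta^2}.
\end{equation}
If $s_1,\ldots,s_n$ are the singular values of $X$, its \emph{defect} at scale $\eta$ is
\[
 \cN(X,\eta)=\tau(V_A^2)=\tau(V_B^2)=\frac1n\sum_a\frac{\eta^2}{\eta^2+s_a^2}.
\]
By Lemma~\ref{l:calculus}(ii),
\begin{equation}\label{eq:lip}
 |\cN(X,\eta)^{1/2}-\cN(X',\eta)^{1/2}|\le\|X-X'\|_2/\eta .
\end{equation}

\begin{lemma}\label{l:return}
Let $\|X\|\le1$ and $0<\eta\le1$. There is a centered Gaussian matrix $Y$ with
\[
 \E YY^*=V_A^2,\qquad\E Y^*Y=V_B^2,\qquad\E\,\cE(Y)\le204\,\frac{\cE(X)+\delta^2}{\eta^2}.
\]
It also satisfies $\E\,\tau((Y^*Y)^2)\le3\,\cN(X,\eta)$.
\end{lemma}

\begin{proof}
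Let $K_1,K_2,\ldots$ be independent copies of a centered optimal coupling, placed in the upper right block. Define
\[
 S_0=V_B,\qquad F_t=K_tS_{t-1},\qquad S_t=RF_t,\qquad Y=\sum_{t\ge1}V_AF_t .
\]
If $M$ is independent of $K_t$, then $\Ln{K_tM}=\Ln M$. Hence $\Ln{S_t}\le\|R\|^t$, and the series converges in $L^2$. Its $t$th term has conditional mean zero given $K_1,\ldots,K_{t-1}$. So all cross terms vanish in $\E Y^*Y$, $\E YY^*$, and $\E\,\cE(Y)$.

\underline{Step 1: second moments.} Since $V_A^2=I-R^*R$ and $\E F_t^*F_t=\E S_{t-1}^*S_{t-1}$,
\[
 \E Y^*Y=\sum_{t\ge1}\big(\E S_{t-1}^*S_{t-1}-\E S_t^*S_t\big)=V_B^2 .
\]
The map $\Phi(x)=\E K_1xK_1^*$ is positive and unital. The partial sums $O_l=\sum_{t=1}^l\E F_tF_t^*$ satisfy $O_0=0$ and $O_{l+1}=\Phi(V_B^2+RO_lR^*)$. As $V_B^2+RR^*=I$, induction gives $O_l\le I$. Therefore
\begin{equation}\label{eq:occupation}
 \sum_{t\ge1}\E F_tF_t^*\le I,\qquad\sum_{t\ge0}\E S_tS_t^*\le I .
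\end{equation}
It follows that $\E YY^*\le V_A^2$. Both sides have normalized trace $\cN(X,\eta)$, so they are equal.

\underline{Step 2: energy.} By the Leibniz rule, $\partial_jS_t=Rz_{jt}+u_{jt}$, where
\[
 z_{jt}=K_t\,\partial_jS_{t-1},\qquad u_{jt}=R(\partial_jK_t)S_{t-1}+(\partial_jR)F_t .
\]
If $\beta\ge0$, $v>0$, and $\beta^2+v^2=1$, then for scalars $z$ and $u$ the Cauchy--Schwarz inequality gives
\[
 |\beta z+u|^2\le\Big(\beta^2+\frac{v^2}2\Big)\Big(|z|^2+\frac{2|u|^2}{v^2}\Big)\le\Big(1-\frac{v^2}2\Big)|z|^2+\frac{2|u|^2}{v^2}.
\]
In singular bases of $X$, the matrices $R$, $V_A$, and $V_B$ are diagonal with entries of this form. Applying the inequality to each entry, we obtain
\[
 \Ln{\partial_jS_t}^2+\tfrac12\Ln{V_Az_{jt}}^2\le\Ln{\partial_jS_{t-1}}^2+2\Ln{V_B^{-1}u_{jt}}^2 .
\]
Summing over $t$ and $j$ gives
\[
 \sum_{j,t}\Ln{V_Az_{jt}}^2\le2\cE(V_B)+4\sum_{j,t}\Ln{V_B^{-1}u_{jt}}^2 .
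\]
By independence and (\ref{eq:occupation}), $\sum_{j,t}\Ln{(\partial_jK_t)S_{t-1}}^2\le\delta^2$. Also by (\ref{eq:occupation}), $\sum_t\Ln{MF_t}^2\le\|M\|_2^2$ for every deterministic $M$. Using $\|V_B^{-1}R\|\le1/\eta$ and (\ref{eq:VR}), we get
\[
 \sum_{j,t}\Ln{V_B^{-1}u_{jt}}^2\le\frac{2\delta^2+16\cE(X)}{\eta^2}.
\]
Finally, $\partial_j(V_AF_t)=V_Az_{jt}+V_A(\partial_jK_t)S_{t-1}+(\partial_jV_A)F_t$. Hence
\[
 \E\,\cE(Y)\le3\Big(\sum_{j,t}\Ln{V_Az_{jt}}^2+\delta^2+\cE(V_A)\Big)\le\frac{3\,(68\cE(X)+9\delta^2)}{\eta^2}.
\]

\underline{Step 3: fourth moment.} Replace $Y$ by the centered Gaussian matrix with the same second moments. Write it as $\sum_ig_iY_i$, with independent real standard normal $g_i$. By Wick's formula,
\[
 \E\,\tau((Y^*Y)^2)=\tau(V_B^4)+\tau(V_A^4)+\sum_{i,l}\tau\big((Y_i^*Y_l)^2\big).
\]
The last sum is at most $\sum_{i,l}\|Y_i^*Y_l\|_2^2=\tau(V_A^4)$ in absolute value. Each of the three terms is thus at most $\cN(X,\eta)$.
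\end{proof}

\begin{lemma}\label{l:step}
Let $\theta=10^{-4}$, $\|X\|\le1$, and $0<\eta\le1$. There is $X'$ with $\|X'\|\le1$ such that
\[
 \cN(X',\theta\eta)\le(1-\theta)\cN(X,\eta),\qquad\cE(X')+\delta^2\le\theta^{-1}(\cE(X)+\delta^2).
\]
\end{lemma}

\begin{proof}
Write $\nu=\cN(X,\eta)$. If $\cN(X,\theta\eta)\le(1-\theta)\nu$, take $X'=X$. Assume from now on that $\nu-\cN(X,\theta\eta)<\theta\nu$.

Let $P$ and $Q$ project onto the left and right singular vectors of $X$ with singular value less than $\theta\eta$. The function
\[
 \frac1{1+x^2}-\frac{\theta^2}{\theta^2+x^2}=\frac{(1-\theta^2)x^2}{(1+x^2)(\theta^2+x^2)}
\]
is nonnegative, and it is at least $\frac13(1+x^2)^{-1}$ for $x\ge\theta$. Evaluating at $x=s_a/\eta$ and averaging gives the first of the bounds
\begin{equation}\label{eq:split}
 \tau((I-P)V_A^2)=\tau((I-Q)V_B^2)\le3\theta\nu,\qquad\tau(Q)\le(1+\theta^2)\nu .
\end{equation}
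The second holds because $Q\le(1+\theta^2)V_B^2$.

Take $Y$ from Lemma~\ref{l:return}, and put $Y_0=PYQ$ and $y=Y_0^*Y_0$. The decomposition $Y=Y_0+(I-P)Y+PY(I-Q)$ is orthogonal. So (\ref{eq:split}) gives $\Ln{Y-Y_0}^2\le6\theta\nu$ and $(1-6\theta)\nu\le\E\,\tau(y)\le\nu$. Compression does not increase singular values, so $\E\,\tau(y^2)\le3\nu$. By the Cauchy--Schwarz inequality,
\[
 \E\,\tau\big(y(I+y)^{-1}\big)\ge\frac{(\E\,\tau(y))^2}{\E\,\tau(y+y^2)}\ge\Big(\frac14-3\theta\Big)\nu .
\]
Let $X_0=X(I-Q)=(I-P)X(I-Q)$. The matrix $X_0+\eta Y_0$ is block diagonal with respect to $P$ and $Q$. Hence
\[
 \E\,\cN(X_0+\eta Y_0,\eta)=\tau((I-Q)V_B^2)+\tau(Q)-\E\,\tau\big(y(I+y)^{-1}\big)\le\Big(\frac34+7\theta\Big)\nu .
\]
The matrix $\widetilde X=X+\eta Y$ differs from $X_0+\eta Y_0$ by $XQ+\eta(Y-Y_0)$. This has $L^2$ norm at most $\eta\sqrt\nu(\sqrt2\,\theta+\sqrt{6\theta})\le0.03\,\eta\sqrt\nu$. By (\ref{eq:lip}) and Minkowski's inequality,
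\[
 \E\,\cN(\widetilde X,\eta)\le\big(\sqrt{0.7507}+0.03\big)^2\nu\le0.81\,\nu .
\]
Since $Y$ is centered, we also have $\E\,\cE(\widetilde X)=\cE(X)+\eta^2\E\,\cE(Y)\le205(\cE(X)+\delta^2)$. By Markov's inequality, with probability at least $0.05$ both
\[
 \cN(\widetilde X,\eta)\le0.9\,\nu\qquad\text{and}\qquad\cE(\widetilde X)\le4100(\cE(X)+\delta^2).
\]

Fix such a realization, and obtain $X'$ by replacing each singular value $s$ of $\widetilde X$ by $\min\{s,1\}$. Apply Lemma~\ref{l:calculus}(i) to the self-adjoint matrix with off-diagonal blocks $\widetilde X$ and $\widetilde X^*$, with $f$ the truncation to $[-1,1]$. This gives $\cE(X')\le\cE(\widetilde X)$, and hence the energy bound. Each truncated singular value contributes at most $\theta^2\eta^2/n$ to $\cN(X',\theta\eta)$. Also $\nu\ge\eta^2/2$, because $\|X\|\le1$. Therefore $\cN(X',\theta\eta)\le(0.9+2\theta^2)\nu\le(1-\theta)\nu$.
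\end{proof}

\subsection{Main Results}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Let $r=\lfloor k/8\rfloor$. If $r<64\log n$, the claim follows from $\Delta\le2$. Otherwise $k\ge512\log n$ and $r\ge k/16$. Take $\rho$ and $q_\alpha$ from Lemma~\ref{l:heat}, and write $J=128(\log n)^2/r^2$. Define $K$ by (\ref{eq:K}). We estimate the three quantities
\begin{equation}\label{eq:three}
 \E\,\cE(K),\qquad\|\E KK^*-I\|_2^2,\qquad\|\E K^*K-I\|_2^2 .
\end{equation}

\underline{Step 1: the case $B=A$.} By (\ref{eq:G}), the linear map $|x\rangle\langle y|\mapsto xGy^*$ is an isometry from $\|\cdot\|_\HS$ to $\Ln\cdot$. It sends $\sqrt\rho$ to $K^0=\sum_\alpha\sqrt{p_\alpha}\,e_\alpha Ge_\alpha^*$, and it sends $[a_j,\sqrt\rho\,]$ to $A_jK^0-K^0A_j$. Hence $\E\,\cE(K^0)\le J$. By (\ref{eq:G}), orthonormality, and Lemma~\ref{l:heat}(i),
\[
 \E K^0K^{0*}=\E K^{0*}K^0=\sum_\alpha p_\alpha e_\alpha e_\alpha^*=I .
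\]
Since $\|p_\alpha^{1/4}e_\alpha\|_2\le1$, Lemma~\ref{l:heat}(iii) gives $\Ln{K-K^0}\le n^2\cdot3\cdot2n^{-8}=6n^{-6}$. By (\ref{eq:bounded}), $\E\,\cE(K)\le2J+288n^{-12}$. Write $\|x\|_1=\tau(|x|)$, so that $\|x\|_2\le\sqrt n\|x\|_1$. Then
\[
 \|\E KK^*-I\|_1\le\Ln{K-K^0}\big(\Ln K+\Ln{K^0}\big)\le18n^{-6},
\]
and the same bound holds for $K^*K$. So the last two quantities in (\ref{eq:three}) are at most $324n^{-11}$.

\underline{Step 2: general $B$.} The weights of the $q_\alpha$ sum to at most $L=n^{26}(11m)^r$. By (\ref{eq:G}),
\begin{align*}
 \E KK^*&=\sum_{\alpha,\beta}\tau\big(q_\alpha(B)^*q_\beta(B)\big)\,q_\alpha(A)q_\beta(A)^*,\\
 \E K^*K&=\sum_{\alpha,\beta}\tau\big(q_\alpha(A)^*q_\beta(A)\big)\,q_\alpha(B)q_\beta(B)^*,
\end{align*}
and $\E\,\cE(K)$ expands in the same way. Thus each quantity in (\ref{eq:three}) is a polynomial of degree at most three in the numbers $\tau(w(A))$ and $\tau(w(B))$, where $w$ has length at most $8r\le k$. Its coefficients do not depend on $B$, and its weight is at most $8mL^8$. All these traces have modulus at most one. Each quantity therefore differs from its value in Step 1 by at most
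\[
 24mL^8(6m)^{-2k}\le24\,n^{208}(11/36)^k\le24\,n^{208}e^{-k}\le n^{-11}.
\]
Using $\|x\|\le\sqrt n\|x\|_2$, we conclude that $\E\,\cE(K)\le2J+Cn^{-11}$, and that $\E KK^*$ and $\E K^*K$ lie within $\gamma=19n^{-5}$ of $I$ in operator norm.

\underline{Step 3: completion.} Let $K'=(1+\gamma)^{-1/2}K$, $P=I-\E K'K'^*$, and $Q=I-\E K'^*K'$. Then $P,Q\ge0$ and $p:=\tau(P)=\tau(Q)\le2\gamma$. If $p=0$, then $K'$ is a coupling. Otherwise let $G'$ be an independent copy of $G$. By (\ref{eq:G}), $K'+p^{-1/2}P^{1/2}G'Q^{1/2}$ is a coupling. Its two summands are independent and centered, so in both cases (\ref{eq:bounded}) gives
\[
 \Delta(A,B)^2\le\E\,\cE(K)+4p\le2J+Cn^{-5}.
\]
Since $r\ge k/16$ and $k\le n^2$, this is at most $C(\log n)^2/k^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:points}]
For any coupling, the matrix with entries $\E|K_{il}|^2$ is doubly stochastic, and $\E\,\cE(K)=n^{-1}\sum_{i,l}\E|K_{il}|^2|a_i-b_l|^2$. By Birkhoff's theorem, some permutation has cost no larger than this. Now apply Theorem~\ref{t:upper}.
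\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
We bound $\Delta$ over $\mathbb C$, which also bounds it over $\mathbb R$. We write $\|\cdot\|_F$ for the unnormalized Frobenius norm.

We use the following result of Lubotzky, Phillips, and Sarnak (1988). For each prime $q\equiv1\pmod{20}$, the group $\mathcal G=\mathrm{PSL}_2(\mathbb F_q)$ has a symmetric generating set $\{g_1,\ldots,g_6\}$ whose Cayley graph has girth at least $h=2\log_5q$ and has all adjacency eigenvalues other than $6$ in $[-2\sqrt5,2\sqrt5]$. For large $n$, the prime number theorem for arithmetic progressions provides such a $q$ in $[n^{1/10},2n^{1/10}]$.

Identify each $g_a$ with its permutation matrix in the regular representation. Every irreducible representation occurs in the regular one, so the sum of the generators is bounded below by $-2\sqrt5$ in every unitary representation. Applied to conjugation, this gives
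\begin{equation}\label{eq:gap}
 \sum_a\|g_aX+Xg_a\|_F^2\ge(12-4\sqrt5)\|X\|_F^2\ge3\|X\|_F^2 .
\end{equation}

\underline{Step 1: a matrix far from its negative.} Let $D=\frac16\diag(1,\ldots,6)$, let $\mathbf J$ be the $6\times6$ matrix of ones, and put $H=(\mathbf J/3-I)D$. The first factor is orthogonal, and every entry of $H$ is nonzero. On $\mathcal V=\mathbb R^6\otimes\mathbb R^{\mathcal G}$, write $H$ for $H\otimes I$, and set $\Gamma=\diag(g_1,\ldots,g_6)$ and $M=\Gamma H$. Then $M^*M=D^2\otimes I$. We claim that, for every complex matrix $X$ of this size,
\begin{equation}\label{eq:M}
 \|X\|_F\le C\omega,\qquad\text{where }\omega=\|MX+XM\|_F+\|M^*X+XM^*\|_F .
\end{equation}
Indeed, $[M^*M,X]=M^*(MX+XM)-(M^*X+XM^*)M$ has norm at most $\omega$. The diagonal entries of $D^2$ are distinct, so $X$ is within $C\omega$ of its block diagonal part $X^\circ=\diag(X_1,\ldots,X_6)$. The $(a,b)$ block of $MX^\circ+X^\circ M$ is $H_{ab}(g_aX_b+X_ag_a)$. Hence $\|g_aX_b+X_ag_a\|_F\le C\omega$ for all $a$ and $b$. Comparing $b$ with $1$ gives $\|X_b-X_1\|_F\le C\omega$. So $\|g_aX_1+X_1g_a\|_F\le C\omega$ for all $a$, and (\ref{eq:gap}) proves the claim.

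\underline{Step 2: weighted shifts with equal traces.} Let $\ell=\lfloor k/h\rfloor+3$. Define $T$ on $\mathcal V^{\mathbb Z/\ell}$ by $(T\xi)_{i+1}=\Omega_i\xi_i$, where $\Omega_0=H$, $\Omega_1=\Gamma$, and all other $\Omega_i$ equal $I$. Define $T'$ in the same way with $-\Gamma$ in place of $\Gamma$. Both are real contractions.

The trace of a word of length at most $k$ in $T$ and $T^*$ is a sum over closed walks on the cycle $\mathbb Z/\ell$. Each walk contributes the trace of the product of its weights, where a backward step carries the transposed weight. A walk that crosses the $\Gamma$-edge an even number of times contributes equally for $T$ and $T'$.

Suppose a closed walk crosses the $\Gamma$-edge an odd number of times. Its winding number is then odd, so it also crosses the $H$-edge. Cut it cyclically at its crossings of the $H$-edge. Each piece is a walk on the remaining path of $\ell-1$ edges, and it starts and ends at endpoints of that path. The weights on the path are orthogonal. So a piece has product $I$ if it returns to its starting point. Otherwise it has product $\Gamma^{\pm1}$ and at least $\ell-1$ steps. The number of pieces of the second kind is odd and is at most $k/(\ell-1)<h$. Expanding in the $\mathbb R^6$ coordinates, the contribution of the walk is a linear combination of traces of products of this many generators. No such product is the identity, since an odd closed walk in the Cayley graph contains a cycle. In the regular representation all these traces vanish. Hence $T$ and $T'$ are $k$-equivalent.

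\underline{Step 3: the distance.} The size of $T$ is $6\ell|\mathcal G|\le96n^{4/5}\le n$ for large $n$. Let $A$ be the direct sum of as many copies of $T$ as fit in dimension $n$, followed by a zero block. Build $B$ from $T'$ in the same way. These matrices are $k$-equivalent, and the projection $\Pi$ onto the zero block has $\tau(\Pi)\le1/2$.

The matrix $T^\ell$ is block diagonal with blocks $M$ or $\Gamma^{-1}M\Gamma$, and $T'^\ell=-T^\ell$. So in a suitable orthonormal basis, $A^\ell=-B^\ell=M\oplus\cdots\oplus M\oplus0$. Telescoping gives $\|A^\ell X+XA^\ell\|_2\le\ell\|AX-XB\|_2$, and likewise for the adjoints. Apply (\ref{eq:M}) to each block of $X$ that joins two copies of $M$. For a block that joins a copy of $M$ to the zero block, use that the singular values of $M$ are at least $1/6$. Summing squares yields
\[
 \|X\|_2^2-\|\Pi X\Pi\|_2^2\le C\ell^2\,\cE(X).
\]
A coupling has $\Ln K^2=1$ and $\Ln{\Pi K\Pi}^2\le\tau(\Pi)\le1/2$. Therefore $\Delta(A,B)\ge c/\ell$. Since $h\ge c\log n$, the theorem follows.
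\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:round}]
Start from $X=0$ and $\eta=1$, and apply Lemma~\ref{l:step} $i$ times. This produces $X$ such that, with $\eta=\theta^i$,
\[
 \cN(X,\eta)\le(1-\theta)^i,\qquad\cE(X)\le\theta^{-i}\delta^2 .
\]
Write $X=U|X|$ with $U$ unitary. Then $R^*=U\psi(|X|/\eta)$. Since $(1-\psi)^2\le1-\psi^2=\varphi^2$ on $[0,\infty)$, we have $\|U-R^*\|_2^2\le\cN(X,\eta)$. By (\ref{eq:bounded}) and (\ref{eq:VR}),
\[
 d(A,B)\le\cE(U)^{1/2}\le\theta^{-3i/2}\delta+2(1-\theta)^{i/2}.
\]
Put $\kappa=\log(1-\theta)/(6\log\theta)$. If $\delta=0$, let $i\to\infty$. If $\delta\ge1$, use $d\le2$. Otherwise take $i=\lfloor\log\delta/(3\log\theta)\rfloor$. The right side is then at most $\delta^{1/2}+2(1-\theta)^{-1/2}\delta^\kappa\le4\delta^\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:free}]
The second and third inequalities follow from the definitions, and the fourth is Theorem~\ref{t:round}. For the first, let $A'$ and $B'$ be as in the definition of $d_W$. The assignments $A_j\mapsto A_j'$ and $B_j\mapsto B_j'$ extend to trace-preserving embeddings $\iota$ and $\iota'$ of the unital $*$-algebras $\mathcal A$ and $\mathcal B$ generated by $A$ and $B$. With $\mathsf E$ denoting trace-preserving conditional expectations, the map
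\[
 \Phi=\iota^{-1}\circ\mathsf E_{\iota(\mathcal A)}\circ\iota'\circ\mathsf E_{\mathcal B}:M_n\to M_n
\]
is unital, trace preserving, and completely positive. By the Kraus representation, $\Phi(x)=\E KxK^*$ for a coupling $K$. Then
\[
 \Ln{A_jK-KB_j}^2=\|A_j\|_2^2+\|B_j\|_2^2-2\operatorname{Re}\tau(A_j^*\Phi(B_j))=\|A_j'-B_j'\|_2^2 ,
\]
and the same holds for the adjoints. Summing over $j$ and taking the infimum gives $\Delta\le d_W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\underline{Part (i):} Combine Theorems~\ref{t:upper} and~\ref{t:round}.

\underline{Part (ii):} Let $k=\lceil C\varepsilon^{-1/\kappa}\log n\rceil$ with $C$ large enough. If $k\le n^2$, part (i) gives $k^*(n,\varepsilon)\le k$. Otherwise $k^*(n,\varepsilon)\le n^2<k$, by the classical result quoted in Section~\ref{sec:setup}.

\underline{Part (iii):} Let $c$ be the constant in Theorem~\ref{t:lower}, let $\varepsilon_0=c/2$, and put $k=\lfloor c\log n/(2\varepsilon)\rfloor$. For large $n$ and $n^{-1/3}\le\varepsilon\le\varepsilon_0$, we have $1\le k\le\sqrt n$. Theorem~\ref{t:lower} gives $k$-equivalent matrices at distance at least $2\varepsilon$. Hence $k^*(n,\varepsilon)\ge k+1\ge c\log n/(2\varepsilon)$.
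\end{proof}

\end{document}
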